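\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddbar}{i\partial\overline{\partial}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Area}{Area}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
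\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Isolated singular points of complete vector fields]{Complete vector fields and their isolated singular points in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Ghys's conjecture on the second jet, in every dimension, for complete vector fields on K\"ahler and pluriclosed manifolds, compact or not. On a Stein manifold, every isolated singular point of a complete vector field has a non-zero eigenvalue.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic vector field is \emph{complete} if its solutions are defined on all of $\C$. Rebelo \cite{Re} found that this global property restricts the germs of the vector field at its singular points. They must be \emph{semicomplete}, meaning that their solutions are single-valued. He proved that, in dimension~$2$, a semicomplete vector field has a non-zero second jet at every isolated singular point. The classification of these germs by Ghys and Rebelo \cite{GR} starts from this fact, and Ferreira, Rebelo and Reis \cite{FRR} built on that classification to describe the singular points of $\C^2$-actions on surfaces.

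Ghys asked whether the statement on the second jet holds in every dimension. The question, now known as \emph{Ghys's conjecture}, was motivated by the study of automorphism groups of complex manifolds; see \cite{RR1}, \cite{RR2}. The answer is affirmative whenever there is a \emph{separatrix}, that is, an invariant analytic curve through the singular point. In dimension~$2$ such a curve is provided by the theorem of Camacho and Sad \cite{CS}, but G\'omez-Mont and Luengo \cite{GL} showed that vector fields in dimension~$3$ need not have one. Rebelo and Reis \cite{RR1} proved the conjecture for vector fields on compact threefolds whose automorphism group has dimension at least~$2$. Their argument uses the geometry of invariant surfaces and is specific to dimension~$3$.

The aim of this paper is to treat complete vector fields in \emph{arbitrary dimension}. We impose no condition on the isolated singular point and assume no additional symmetry. Our only assumption concerns the ambient manifold. Recall that a Hermitian metric with fundamental form $\omega$ is \emph{pluriclosed} if $\partial \overline{\partial} \omega = 0$. K\"ahler metrics are pluriclosed, so that $\C^n$, Stein manifolds and quasi-projective manifolds all carry such metrics. So does every compact complex surface \cite{Ga}.

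\begin{maintheorem}
Let $X$ be a complete holomorphic vector field on a complex manifold $M$ of any dimension, not necessarily compact, and let $p$ be an isolated singular point of $X$.
\begin{itemize}
\item[(i)] If $M$ carries a pluriclosed metric, then the second jet of $X$ at $p$ is not zero.
\item[(ii)] If $M$ carries a K\"ahler metric and all the eigenvalues of $X$ at $p$ are zero, then there is a non-constant holomorphic map $\phi : \C P(1) \to M$ with $\phi(\infty) = p$ whose restriction to $\C$ is a solution of $X$. In particular, $X$ has a separatrix at $p$.
\item[(iii)] If $M$ is Stein, for instance if $M = \C^n$, then $X$ has a non-zero eigenvalue at $p$.
\end{itemize}
\end{maintheorem}

\begin{remark}
The metrics need not be complete. Since flows lift to covering spaces, it is also enough that some covering of $M$ satisfy the assumption. Item~(i) is sharp in every dimension, as shown by $\sum z_j^2 \, \partial/\partial z_j$ on a product of projective lines.

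For surfaces, item~(iii) follows from the separatrix theorem; compare \cite{ISY}, and see \cite{G2} for singular Stein surfaces. On a \emph{compact} K\"ahler manifold, the flow of a vector field with a zero lies in a linear algebraic group acting meromorphically (\cite{Fu}, \cite{Li}), and item~(ii) can be derived from the theory of these actions. No such structure is available for transcendental vector fields on open manifolds.
\end{remark}

The same proof applies to autonomous systems with the Painlev\'e property, for which no completion is given in advance.

\begin{theorem}\label{painleve}
Let $X$ be a holomorphic vector field on $\C^n$ all of whose solutions extend meromorphically to $\C$, and let $p$ be an isolated singular point of $X$. Then the second jet of $X$ at $p$ is not zero. If all the eigenvalues of $X$ at $p$ are zero, then $X$ has a non-constant rational solution tending to $p$ as $t \to \infty$.
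\end{theorem}

These results do not settle Ghys's conjecture for arbitrary semicomplete germs, nor for arbitrary compact manifolds. Solutions of semicomplete vector fields may have natural boundaries, as those of Halphen's equations do \cite{G1}, and the area estimates that we draw from the metric cannot be expected in that situation.

What replaces the separatrix theorem in our argument is a local result, Theorem~\ref{escape}, valid for \emph{every} isolated singular point with zero eigenvalues. It provides a holomorphic arc $\gamma(\eps)$ through the singular point such that the complex time needed to go from $\gamma(\eps)$ to a fixed sphere is comparable to an exact power $|\eps|^{-a}$. The area of the solution through $\gamma(\eps)$, on a disc of radius a large multiple of $|\eps|^{-a}$, can then be estimated on a Hartogs figure, in the spirit of the extension theorems of Siu \cite{Siu} and Ivashkovich \cite{Iv}. It follows that this solution leaves the neighborhood of $p$ only on a small set of times, and Cauchy's formula finishes the proof.

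To find the arc, we attach to the iterates of $X$ a graded sequence of ideals. We then renormalize $X$ along a suitable divisor computing the log canonical threshold of this sequence. If the renormalized vector field had entire solutions, their growth would produce a valuation contradicting the choice of the divisor. The existence of the divisor rests on theorems of Xu \cite{Xu} and Birkar \cite{Bi}. The use of the lemma on the logarithmic derivative is inspired by McQuillan's work on entire curves tangent to foliations \cite{Mc}.

The paper is organized as follows. Section~\ref{local} introduces escape times, states Theorem~\ref{escape}, and contains the argument based on Cauchy's formula. In Section~\ref{global} we prove the area estimates and deduce the Main Theorem and Theorem~\ref{painleve} from Theorem~\ref{escape}. The rest of the paper is devoted to Theorem~\ref{escape}. The divisor is selected in Section~\ref{valuations} and the renormalized vector field is studied in Section~\ref{entire}. Section~\ref{polyhedron} proves Proposition~\ref{structure}, the statement of birational geometry on which the selection depends.

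\section{Local facts about escape times}\label{local}

In what follows $X = \sum X_j \, \partial/\partial z_j$ is holomorphic on a neighborhood of the closed ball of radius~$2$ in $\C^n$ and vanishes only at the origin. The open unit ball is denoted by $B$. We write $\D(r)$ for the disc $\{|t|<r\} \subset \C$, and set $\D = \D(1)$ and $\D^* = \D \setminus \{0\}$. The letter $C$ stands for positive constants that may change from line to line.

Let $\fm$ be the maximal ideal of the origin. We fix an integer $\mu \geq 2$ such that $\fm^\mu \subset (X_1, \ldots, X_n)$ in the ring of germs. In particular,
\begin{equation}\label{loj}
|z|^\mu \leq C \, |X(z)| \quad \text{for } z \in \overline{B}.
\end{equation}

For $z \in B$, let $\phi_z$ be the solution of $X$ with $\phi_z(0) = z$. The \emph{escape time} $d_X(z) \in (0, \infty]$ is the largest $r$ such that $\phi_z$ is holomorphic on $\D(r)$ with values in $B$. If $d_X(z)$ is finite, then $\phi_z$ extends to a neighborhood of the closed disc of radius $d_X(z)$, and $\phi_z(t_0) \in \partial B$ for some $t_0$ with $|t_0| = d_X(z)$.

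\begin{lemma}\label{psh}
The function $-\log d_X$ is plurisubharmonic on $B$, and $d_X(z) \to \infty$ as $z \to 0$. If the second jet of $X$ at the origin vanishes, then $d_X(z) \geq C^{-1} |z|^{-2}$ for $|z| < 1/2$.
\end{lemma}

\begin{proof}
By continuous dependence on initial conditions, $d_X$ is lower semicontinuous. Since $d_X(0) = \infty$, it tends to infinity at the origin. For $b \in \partial B$ write
$$
\frac{1}{1 - \langle \phi_z(t), b \rangle} = \sum_{j \geq 0} c_{b,j}(z) \, t^j .
$$
The radius of convergence is at least $d_X(z)$, with equality when $b = \phi_z(t_0)$. Hence
$$
-\log d_X = \sup_b \, \limsup_{j \to \infty} \frac{1}{j} \log |c_{b,j}| .
$$
The functions $j^{-1} \log |c_{b,j}|$ are plurisubharmonic and locally uniformly bounded above. Fatou's lemma then gives the sub-mean value inequality for $-\log d_X$.

Finally, if $|X(z)| \leq C|z|^3$, then along any ray the solution $\phi_z$ needs a time at least $(8C|z|^2)^{-1}$ to double its norm.
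\end{proof}

We can now state the local theorem on which the paper is based. It does not assume that $X$ is semicomplete.

\begin{theorem}\label{escape}
Assume that all the eigenvalues of $X$ at the origin are zero. Then there are a germ of holomorphic map $\gamma : (\C, 0) \to (\C^n, 0)$ and an integer $a \geq 1$ such that
$$
0 < \liminf_{\eps \to 0} \, |\eps|^a \, d_X(\gamma(\eps)) < \infty .
$$
\end{theorem}

The point of the statement is the absence of logarithmic factors, and for this the singular point must be isolated. Indeed, the complete vector field $xy(x \, \partial/\partial x - y \, \partial/\partial y)$ has escape time comparable to $|xy|^{-1} \log (1/|(x,y)|)$ near the origin. Theorem~\ref{escape} will be proved in Section~\ref{entire}. It will be used in the following form.

\begin{corollary}\label{density}
In Theorem~\ref{escape}, we can assume that $\gamma$ maps $\D$ to $B$ and that $d_X(\gamma(\eps)) \geq 2|\eps|^{-a}$ on $\D^*$. Moreover, there is $R \geq 2$ such that the set $\{ \eps : d_X(\gamma(\eps)) \leq R|\eps|^{-a} \}$ has Lebesgue density~$1$ at $\eps = 0$.
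\end{corollary}

\begin{proof}
For the first assertion, replace $\gamma(\eps)$ by $\gamma(\lambda \eps)$ with $\lambda$ small. The function $g(\eps) = -\log (|\eps|^a d_X(\gamma(\eps)))$ is then subharmonic and bounded above on $\D^*$. It extends subharmonically to $\D$, with $g(0) = \limsup_{\eps \to 0} g(\eps) > -\infty$. The mean of $g$ on $\D(\rho)$ is at least $g(0)$, while its supremum on $\D(\rho)$ tends to $g(0)$ as $\rho \to 0$. Therefore $\{ g < g(0) - 1 \}$ has density zero at the origin.
\end{proof}

The solutions produced in Section~\ref{global} will be of the following kind.

\begin{definition}
Let $r, N \geq 1$. Consider a closed disc $D$ with $\D(r) \subset D \subset \overline{\D(4r)}$. Let $D_1, \ldots, D_k$ be open discs whose closures are pairwise disjoint and lie in the interior of $D$. Assume that $k \leq N$ and that the sum of their radii is at most $N$. A \emph{perforated solution of type $(r,N)$} is a solution $\phi$ of $X$, holomorphic on a neighborhood of $\Omega = D \setminus \bigcup D_i$, such that
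$$
\phi(t) \in B \quad \text{and} \quad d_X(\phi(t)) \leq |t| \quad \text{for every } t \in \Omega .
$$
\end{definition}

\begin{lemma}\label{cauchy}
\mbox{}
\begin{enumerate}
\item If the second jet of $X$ at the origin vanishes, then every perforated solution satisfies $N \geq C^{-1} r^{1/(4\mu)}$, where $C$ depends only on $X$.
\item If there are perforated solutions with $N$ bounded and $r$ arbitrarily large, then $X$ has a non-constant solution defined on some set $\{|t| > \rho_0\}$ and tending to the origin as $t \to \infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We can assume that $r$ is large and that $3N < r^{1/\mu}$. By Cauchy's formula $\phi = \phi_{\rm out} + \phi_{\rm in}$, where $\phi_{\rm out}$ is the integral over $\partial D$ and $\phi_{\rm in}$ is the sum of the integrals over the circles $\partial D_i$. We have $|\phi_{\rm out}'| \leq C/r$ on $\D(r/2)$.

Let $3N < \rho \leq \sqrt{r}$. If the radius of each $D_i$ is increased by $\rho/(8N)$, the resulting discs cover a part of the segment $[\rho, 2\rho]$ of length at most $2N + \rho/4 < \rho$. So there is $t \in [\rho, 2\rho]$ at distance at least $\rho/(8N)$ from all the $D_i$. At this point
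\begin{equation}\label{inner}
|\phi_{\rm in}(t)| \leq 8N^2/\rho \quad \text{and} \quad |\phi_{\rm in}'(t)| \leq 64 N^3/\rho^2 .
\end{equation}

Let $t_1$ be such a point for $\rho = \sqrt{r}$. Then $|X(\phi(t_1))| = |\phi'(t_1)| \leq CN^3/r$, and (\ref{loj}) gives $|\phi(t_1)| \leq C N^2 r^{-1/\mu}$. From (\ref{inner}) and the bound on $\phi_{\rm out}'$ we get
$$
|\phi_{\rm out}(t)| \leq C N^2 r^{-1/\mu} \quad \text{for } |t| \leq 2\sqrt{r} .
$$
Now let $t_2$ be such a point for $\rho = r^{1/\mu}$. Then $|\phi(t_2)| \leq C N^2 r^{-1/\mu}$. On the other hand $d_X(\phi(t_2)) \leq 2 r^{1/\mu}$, so that $|\phi(t_2)| \geq C^{-1} r^{-1/(2\mu)}$ by Lemma~\ref{psh}. Comparing the two inequalities proves~(1).

(2) Take a sequence of perforated solutions with $r \to \infty$. After passing to a subsequence, $k$ is constant and the center of each $D_i$ either converges or goes to infinity. Thus, for some $\rho_0$, every compact subset of $\{|t| > \rho_0\}$ is eventually contained in $\Omega$. By Montel's theorem a subsequence converges to a solution $\phi : \{|t| > \rho_0\} \to \overline{B}$. The inequality on escape times and Lemma~\ref{psh} show that $\phi$ never vanishes. Being bounded, $\phi$ extends holomorphically to $t = \infty$. Hence $X(\phi(t)) = \phi'(t) \to 0$ as $t \to \infty$, and so $\phi(\infty) = 0$.
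\end{proof}

\section{Global estimates for the area of solutions}\label{global}

We treat the Main Theorem and Theorem~\ref{painleve} together. In the setting of the latter, we take $M = \C P(n)$ and let $\omega$ be the Fubini--Study form. Choose coordinates centered at $p$ as in Section~\ref{local}. In both settings every $\phi_z$, $z \in B$, extends to a holomorphic map $\C \to M$, which is a solution of $X$ whenever it lies in the coordinate ball. Set
$$
\Area(z, r) = \int_{\D(r)} \phi_z^* \, \omega .
$$

\begin{lemma}\label{holes}
There is a constant $C_0 \geq 1$ with the following property. Suppose that $d_X(z) \leq r < \infty$ and that $N = C_0 (1 + \Area(z, 4r))$ satisfies $2N < d_X(z)$. Then $X$ has a perforated solution of type $(r, N)$.
\end{lemma}

\begin{proof}
There are $\kappa, \kappa' \in (0,1)$ such that, for every $b \in \partial B$, the solution through $b$ maps $\D(\kappa)$ into $\{1/2 < |z| < 2\}$ and has area at least $\kappa'$ on $\D(\kappa)$. Consider the set
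$$
K = \{ t : |t| \leq 3r, \; \phi_z(t) \in \partial B \} .
$$
A maximal $2\kappa$-separated subset of $K$ has at most $\Area(z,4r)/\kappa'$ points, and the open discs of radius $2\kappa$ about these points cover $K$. Whenever the closures of two discs meet, replace them by one disc containing both, with radius at most the sum of their radii. This process ends with discs $D_i$ that cover $K$ and have disjoint closures. For a suitable $C_0$, both their number and the sum of their radii are at most $N$.

Since $2N < r$, there is a closed disc $D$ centered at $0$, with radius in $[2r, 3r]$, whose boundary misses the closures of the $D_i$. Discard the discs lying outside $D$. The set $\Omega = D \setminus \bigcup D_i$ is connected and disjoint from $K$. It meets $\D(d_X(z))$ because $2N < d_X(z)$. Hence $\phi_z(\Omega) \subset B$.

Choose $t_0$ with $|t_0| = d_X(z) \leq r$ and $\phi_z(t_0) \in \partial B$. Then $d_X(\phi_z(t)) \leq |t - t_0|$ on $\Omega$, and it remains to translate $t_0$ to the origin.
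\end{proof}

Assume now that all the eigenvalues of $X$ at $p$ are zero, and let $\gamma$, $a$ and $R$ be as in Corollary~\ref{density}. Define
$$
\Psi(\eps, \tau) = \phi_{\gamma(\eps)}(\tau/\eps^a), \qquad (\eps, \tau) \in \D^* \times \C .
$$
On $\D^* \times \D(2)$ this map is holomorphic with values in $B$, so it extends holomorphically to $\D \times \D(2)$. Thus $\Psi$ is defined on
$$
\mathcal{H} = (\D^* \times \C) \cup (\D \times \D(2)) .
$$
If $X$ is complete, then $\Psi$ is holomorphic on $\mathcal{H}$. In the setting of Theorem~\ref{painleve} it is meromorphic on $\mathcal{H}$. This follows from Rothstein's theorem \cite{Ro}: a holomorphic function on $\D^* \times \D(2)$ that extends meromorphically to each line $\{\eps\} \times \C$ extends meromorphically to $\D^* \times \C$. Put $\theta = \Psi^* \omega$ and
$$
\alpha(\eps) = \Area \big( \gamma(\eps), 4R|\eps|^{-a} \big) = \int_{\D(4R)} \Psi(\eps, \cdot)^* \, \omega .
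$$

\begin{lemma}\label{area}
\mbox{}
\begin{enumerate}
\item If $X$ is complete and $\omega$ is pluriclosed, then $\alpha(\eps) |\eps|^{\beta - 2}$ is integrable on $\D(1/2)$ for every $\beta \in (0,1)$.
\item If $\omega$ is K\"ahler, then in both settings $\alpha$ is bounded on $\D(1/2) \setminus \{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f$ be a smooth convex function on $\R$ with $f = 0$ on $(-\infty, 0]$ and $f' \geq 1$ on $[1, \infty)$. Let $\chi_1(\eps)$ be a smooth function equal to $1$ for $|\eps| \leq 1/2$ and to $0$ for $|\eps| \geq 3/4$. Let $\chi_2(\tau)$ be a smooth function equal to $0$ for $|\tau| \leq 1/2$ and to $1$ for $|\tau| \geq 1$. For $\eta \in (0,1)$ set
$$
h = \log \frac{12R}{|\tau|} + |\eps|^\beta + \eta \log |\eps| , \qquad \chi = \chi_1(\eps) \, \chi_2(\tau) \, f(h) .
$$
The constants below do not depend on $\eta$. On the support of $\chi$ we have $0 \leq h \leq C$, $|\tau| \leq C$ and $|\eps| \geq e^{-C/\eta}$. Hence $\chi$ has compact support in $\D^* \times \C$, and Stokes' theorem gives
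$$
\int \ddbar \chi \wedge \theta = 0 .
$$

On $P = \{ 0 < |\eps| < 1/2, \; |\tau| > 1 \}$ we have $\ddbar \chi \geq f'(h) \, \ddbar |\eps|^\beta$. The rest of the support of $\chi$ lies in a compact subset of $\mathcal{H}$ independent of $\eta$, on which $\theta$ is bounded. There the coefficients of $\ddbar \chi$ are bounded by $C(|\eps|^{\beta-2} + \eta^2 |\eps|^{-2})$, and the integral of this function over $\{ e^{-C/\eta} \leq |\eps| \leq 1 \}$ is bounded independently of $\eta$. Since $\theta \geq 0$, we obtain
$$
\int_P f'(h) \, \ddbar |\eps|^\beta \wedge \theta \leq C .
$$
As $\eta \to 0$, the limit of $h$ exceeds $1$ wherever $|\tau| \leq 4R$. By Fatou's lemma, the part of $\alpha$ coming from $\{ 1 < |\tau| < 4R \}$ is integrable against $|\eps|^{\beta - 2}$. The part coming from $\{ |\tau| \leq 1 \}$ is bounded.

(2) Here $\theta$ is a closed positive $(1,1)$-current on $\mathcal{H}$, smooth off a discrete set. We use Siu's extension theorem \cite{Siu}: a closed positive $(1,1)$-current defined off an irreducible hypersurface, and also near one of its points, extends across the hypersurface as a closed positive current. Thus $\theta$ extends to $\D \times \C$, where it equals $\ddbar g$ for a plurisubharmonic function $g$. This function is smooth on $\D \times \D(2)$. Jensen's formula gives
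$$
\alpha(\eps) \leq C \Big( \max_{|\tau| = 8R} g(\eps, \tau) - g(\eps, 0) \Big) ,
$$
and the right-hand side is bounded for $|\eps| \leq 1/2$.
\end{proof}

Granting Theorem~\ref{escape}, we can now prove the results of the introduction.

\begin{proof}[Proof of the Main Theorem]
(i) Suppose that the second jet vanishes. Then the eigenvalues are zero and the preceding construction applies. Take $\beta = 1/(8\mu)$. By Lemma~\ref{area}, the function $|\eps|^{-2}$ is integrable on $\{ \eps \in \D(1/2) : \alpha(\eps) > |\eps|^{-\beta} \}$, so this set has density zero at the origin. Corollary~\ref{density} then yields a sequence $\eps \to 0$ along which
$$
2|\eps|^{-a} \leq d_X(\gamma(\eps)) \leq R|\eps|^{-a} \quad \text{and} \quad \alpha(\eps) \leq |\eps|^{-\beta} .
$$
By Lemma~\ref{holes}, there are perforated solutions with $r = R|\eps|^{-a} \to \infty$ and $N \leq C r^{1/(8\mu)}$. This contradicts Lemma~\ref{cauchy}(1).

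(ii) Now $\alpha$ is bounded, so the same argument gives perforated solutions with $N$ bounded and $r \to \infty$. Lemma~\ref{cauchy}(2) provides a non-constant solution tending to $p$ as $t \to \infty$. It extends to $\C$ because $X$ is complete, and hence to $\C P(1)$.

(iii) A Stein manifold is K\"ahler and admits no non-constant holomorphic map from $\C P(1)$. So (iii) follows from (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{painleve}]
We can assume that the eigenvalues are zero. As in item~(ii), there are perforated solutions with $N$ bounded and $r \to \infty$. By Lemma~\ref{cauchy}(1), the second jet is not zero. The solution given by Lemma~\ref{cauchy}(2) is meromorphic on $\C$ and holomorphic at infinity, so it is rational.
\end{proof}

\section{On the valuations attached to a singular point with zero eigenvalues}\label{valuations}

From now on $X$ is as in Theorem~\ref{escape}. Let $Z = \sum Z_j \, \partial/\partial z_j$ be its Taylor polynomial of degree
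$$
k_0 = (2n^2 + 1)\mu .
$$
By Nakayama's lemma, the $Z_j$ and the $X_j$ generate the same ideal of germs. Choose an affine Zariski neighborhood $V \subset \C^n$ of the origin on which $Z$ has no other zero, and let $\cR$ be its ring of regular functions. Then $\fm^\mu \subset (Z_1, \ldots, Z_n)$ in $\cR$.

We first recall some notions from \cite{JM}. Let $\Val$ be the set of non-trivial real valuations of $\C(z) = \C(z_1, \ldots, z_n)$ that are zero on $\C^*$ and non-negative on $\cR$. For an ideal $\fa$, we write $v(\fa)$ for the minimum of $v$ on $\fa$.

A \emph{log smooth model} is a projective birational morphism $Y \to V$, with $Y$ smooth, together with a simple normal crossing divisor outside which the morphism is an isomorphism. At a point $\xi \in Y$, not necessarily closed, let $g_1, \ldots, g_r$ be local equations for the components of the divisor through $\xi$. Complete them by units $g_{r+1}, \ldots, g_n$ so that $dg_1, \ldots, dg_n$ are independent at $\xi$, and set $\partial_i = g_i \, \partial/\partial g_i$. The \emph{log discrepancy} $A(v) \in (0, \infty]$ is the supremum, over all log smooth models, of the number
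\begin{equation}\label{logdisc}
v \big( \det (\partial_i z_j) \big) ,
\end{equation}
computed at the center $\xi$ of $v$. One has $A(v) \geq v(\fm)$.

When $\xi$ is the generic point of a stratum of the divisor, the valuations that are monomial in $g_1, \ldots, g_r$ form, together with the trivial valuation, a cone $\R_{\geq 0}^r$. We call it a \emph{cone of the model}. Its elements are the \emph{quasi-monomial} valuations. On this cone $A$ is given by (\ref{logdisc}) and is a linear form with integer coefficients. For $f \in \cR \setminus \{0\}$, the function $v \mapsto v(f)$ is the minimum of finitely many such forms. The rational rays are spanned by divisorial valuations $\ord_E$, and we write $A(E) = A(\ord_E)$.

We measure the order of $Z$ along $v \in \Val$ in two ways:
$$
\delta(v) = \inf_{f \in \C[z] \setminus \{0\}} \big( v(Zf) - v(f) \big) , \qquad
\Lambda(v) = \inf_{k \geq 1} \, \min_{j} \frac{v(Z^k z_j)}{k} .
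$$
The inequality $v(Zf) \geq v(f) + \delta(v)$ extends to rational functions. Clearly
\begin{equation}\label{compare}
\delta(v) \leq \Lambda(v) \quad \text{and} \quad 0 \leq \Lambda(v) \leq \mu \, v(\fm) .
\end{equation}
The last inequality expresses the fact that the singular point is isolated. It shows that $\Lambda(v) > 0$ only if $v$ is centered at the origin. Define
$$
c = \inf \{ A(v)/\Lambda(v) : v \in \Val, \; \Lambda(v) > 0 \} .
$$
(Thresholds of a similar kind for foliations on surfaces appear in \cite{PS}.) We say that $v \in \Val$ is \emph{extremal} if $A(v) = c \, \Lambda(v)$.

\begin{lemma}\label{linear}
On a cone of a log smooth model we have $v(\partial_i f) \geq v(f)$ for all $f \in \C(z)$, and $\delta(v) = \min_i v(Zg_i/g_i)$. In particular, $\delta$ is continuous and piecewise linear on the cone, with integer coefficients. Moreover $1/\mu \leq c \leq 2n^2$.
\end{lemma}

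\begin{proof}
The valuation ideals of $v$ in $\cO_{Y,\xi}$ are generated by monomials in $g_1, \ldots, g_r$, so they are preserved by the $\partial_i$. This gives the first inequality. The formula for $\delta$ follows, since $Z = \sum (Zg_i/g_i) \, \partial_i$.

The lower bound for $c$ follows from (\ref{compare}). For the upper bound, choose linear coordinates in which the linear part of $Z_i$ involves only the $z_j$ with $j > i$. The monomial valuation with $v(z_i) = n + i - 1$ satisfies $v(Z_i) \geq v(z_i) + 1$. Hence $\delta(v) \geq 1$, while $A(v) \leq 2n^2$.
\end{proof}

New valuations will be constructed by means of the next lemma. A \emph{semivaluation} on a $\C$-algebra $S$ is a map $w : S \to \R \cup \{\infty\}$ satisfying the axioms of a valuation, with $w(\C^*) = 0$, except that it may be infinite at non-zero elements. A derivation $\partial$ of $S$ is \emph{$w$-bounded} if $w(\partial F) \geq w(F)$ for every $F \in S$. This property persists when elements at which $w$ is finite are inverted.

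\begin{lemma}\label{jacobian}
Let $w$ be a semivaluation on an integral $\C$-algebra $S$, and let $\partial_1', \ldots, \partial_n'$ be $w$-bounded derivations. Let $h : \C[z] \to S$ be a homomorphism and set $\mathcal{J} = \det(\partial_i' h(z_j))$. Assume that $w(\mathcal{J}) < \infty$ and that $w(h(z_j)) > 0$ for every $j$. Then $v = w \circ h$ belongs to $\Val$, and $A(v) \leq w(\mathcal{J})$.
\end{lemma}

\begin{proof}
By Cramer's rule, $\mathcal{J} \, h(\partial f/\partial z_j)$ is an $S$-linear combination of the $\partial_i' h(f)$. So the proper ideal $\{ v = \infty \}$ of $\C[z]$ is stable under partial derivatives, and is therefore zero. Thus $v$ is a valuation centered at the origin. After localizing $S$, we can extend $h$ to $\C(z)$.

Let $g_1, \ldots, g_n$ be as in (\ref{logdisc}). The chain rule gives
$$
w(\mathcal{J}) + v \big( \det (\partial g_i/\partial z_j) \big) = w \big( \det (\partial_i' h(g_j)) \big) \geq \sum_j v(g_j) .
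$$
This says that the number (\ref{logdisc}) is at most $w(\mathcal{J})$.
\end{proof}

The proof of the next lemma borrows the generic discs of the theory of non-archimedean differential equations.

\begin{lemma}\label{invariant}
A quasi-monomial valuation $v \in \Val$ is extremal if and only if $A(v) = c \, \delta(v)$.
\end{lemma}

\begin{proof}
Since $A \geq c\Lambda \geq c\delta$, it suffices to show that $\delta(v) = \Lambda(v)$ when $v$ is extremal. Otherwise, choose $\lambda$ with $\delta(v) < \lambda < \Lambda(v)$. Let $S$ be the ring of series $\sum_{k \geq 0} f_k t^k$ with $f_k \in \C(z)$ and $v(f_k) - k\lambda \to \infty$. Equip it with the Gauss valuation $w = \min_k (v(f_k) - k\lambda)$. The formal flow
$$
h(f) = \sum_{k \geq 0} \frac{Z^k f}{k!} \, t^k
$$
is a homomorphism $\C[z] \to S$, and $w(h(z_j)) > 0$ for every $j$.

Choose $i_0$ with $\delta(v) = v(Zg_{i_0}/g_{i_0})$. We apply Lemma~\ref{jacobian} to $t \, \partial/\partial t$ and to the $\partial_i$ with $i \neq i_0$, acting on the coefficients. The coefficient of $t$ in $\mathcal{J}$ is $\pm (Zg_{i_0}/g_{i_0}) \det(\partial_i z_j)$. Hence $v' = w \circ h$ satisfies
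$$
A(v') \leq \delta(v) + A(v) - \lambda < A(v) .
$$
On the other hand, for $l \geq 1$,
$$
v'(Z^l z_j) = \min_{k \geq 0} \big( v(Z^{k+l} z_j) - k\lambda \big) \geq l \, \Lambda(v) .
$$
So $\Lambda(v') \geq \Lambda(v)$, which contradicts the definition of $c$.
\end{proof}

The following proposition will be proved in Section~\ref{polyhedron}.

\begin{proposition}\label{structure}
Extremal valuations exist. Together with the trivial valuation, they form a finite union of rational simplicial cones, each contained in a cone of a fixed log smooth model.
\end{proposition}

It allows us to select the divisor along which $X$ will be renormalized.

\begin{corollary}\label{vertex}
There are an extremal valuation $v = \ord_E$ and non-zero polynomials $f_1, \ldots, f_l$ with the following properties. The number $a = \delta(v) = \Lambda(v)$ is a positive integer, and every $v' \in \Val$ with $\Lambda(v') \geq a$ and $v' \neq v$ satisfies
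$$
\big( A(v'), v'(f_1), \ldots, v'(f_l) \big) > \big( A(v), v(f_1), \ldots, v(f_l) \big)
$$
in the lexicographic order.
\end{corollary}

\begin{proof}
Let $Y$ be the model of Proposition~\ref{structure}. The extremal valuations with $A = 1$ form a finite union $\Sigma$ of rational simplices. A valuation in a cone of $Y$ is determined by its values on finitely many ideal sheaves $\fa$, namely those of the strata. There is a line bundle $H$ on $Y$ such that $H$ and all the $\fa \otimes H$ are globally generated. So each $v(\fa)$ is determined by the values of $v$ on finitely many rational functions. Consequently, there are non-zero polynomials $f_1, \ldots, f_l$ whose values separate the points of $\Sigma$.

Minimize $v(f_1), \ldots, v(f_l)$ successively on $\Sigma$. At each step the set of minimizers is a non-empty finite union of rational polytopes, and at the end it is a single point. This point is rational, so it is a multiple of some $v = \ord_E$. By Lemma~\ref{invariant}, the integer $a = \delta(v)$ equals $\Lambda(v) > 0$. Finally, if $\Lambda(v') \geq a$, then $A(v') \geq ca = A(v)$, and in the case of equality $v'/A(v)$ belongs to $\Sigma$.
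\end{proof}

\section{Renormalized vector fields with entire solutions}\label{entire}

We begin with a lemma that turns the growth of entire functions into a semivaluation. Let $U \subset \C^n$ be a polydisc with coordinates $u = (u_1, \ldots, u_n)$. Let $\psi_1, \ldots, \psi_m$ be non-zero holomorphic functions of $(\tau, u) \in \C \times U$, not all independent of $\tau$. Denote by $S_0$ the $\C$-algebra generated by the $\psi_i$ and their partial derivatives of all orders.

\begin{lemma}\label{nevanlinna}
Let $Q \in S_0 \setminus \{0\}$ and $S = S_0[1/Q]$. Let $H_0, \ldots, H_l$ be non-zero elements of $S$ that are holomorphic on $\C \times U$. Then there is a semivaluation $w$ on $S$ with the following properties:
\begin{enumerate}
\item $w$ is finite at the $\psi_i$ and at the $H_j$;
\item the derivations $\partial/\partial \tau$ and $\partial/\partial u_i$ are $w$-bounded;
\item setting $\nu(w) = \min \{ 0, w(\psi_1), \ldots, w(\psi_m) \}$, the vector $(w(H_0), \ldots, w(H_l), \nu(w))$ is strictly negative in the lexicographic order.
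\end{enumerate}
\end{lemma}

\begin{proof}
If all the $\psi_i$ are polynomials in $\tau$, take $w = -\deg_\tau$. Then $w(H_j) \leq 0$ because $H_j$ is holomorphic, and $\nu(w) < 0$. So we assume that some $\psi_i$ is not a polynomial in $\tau$. We can also assume that $U$ is the unit polydisc.

For $x \geq 2$, let $P_x = \{ |\tau| \leq x, \; |u_i| \leq 1 - 1/x \}$, and let $m_x$ denote the mean over its distinguished boundary. If $F \neq 0$ is holomorphic on $\C \times U$, then $m_x(\log |F|)$ is non-decreasing in $x$, so that
\begin{equation}\label{jensen}
m_x(\log |F|) \geq -C_F .
\end{equation}
The function $T(x) = m_x(\log^+ \max_i |\psi_i|)$ is continuous and non-decreasing. Moreover $T(x)/\log x \to \infty$. Indeed, otherwise Poisson's inequality would give $|\psi_i| \leq x^C$ on $\{ |\tau| \leq x/2, \; |u_j| \leq 1/4 \}$ for arbitrarily large $x$, and the $\psi_i$ would be polynomials in $\tau$.

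By Borel's lemma \cite[Lemma 2.4]{Ha}, there is a sequence $x \to \infty$ along which $T(x + 1/T(x)) \leq 2T(x)$. We work along this sequence and write $T = T(x)$. The symbol $\partial$ stands for any of the $n+1$ partial derivatives.

\smallskip

\noindent \emph{Claim.} For $F \in S_0 \setminus \{0\}$ we have $m_x(\log^+ |\partial F/F|) = o(T)$. For $F \in S \setminus \{0\}$ we have $m_x(\, |\log |F|| \,) = O(T)$.

\smallskip

\noindent \emph{Proof of the Claim.} Let $F \in S_0 \setminus \{0\}$ and set $x' = x + 1/(3T)$. The inequalities of Poisson and Cauchy give $\log^+ |F| \leq (xT)^C$ on $P_{x'}$. Let $\zeta$ be the variable of differentiation, and write $F = \zeta^k F_1$, where the restriction $F_2$ of $F_1$ to $\{ \zeta = 0 \}$ is not identically zero. The same kind of bound holds for $F_1$ and $F_2$.

Nevanlinna's lemma on the logarithmic derivative \cite[Lemma 2.3]{Ha} has the following consequence. If $f$ is holomorphic on $\{|\zeta| \leq \rho'\}$, $f(0) \neq 0$ and $1/2 \leq \rho < \rho'$, then the mean of $\log^+ |f'/f|$ on $\{|\zeta| = \rho\}$ is at most
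$$
C \Big( 1 + \log^+ \log^+ \sup |f| + \log^+ \log^+ \frac{1}{|f(0)|} + \log^+ \rho' + \log^+ \frac{1}{\rho' - \rho} \Big) ,
$$
with $C$ absolute. Apply this to $F_1$ in the variable $\zeta$, and average over the other variables. By the analogue of (\ref{jensen}) for $F_2$, the mean of $\log^+ (1/|F_2|)$ is at most $(xT)^C$. The concavity of the logarithm now gives
$$
m_x(\log^+ |\partial F/F|) = O(\log (xT)) = o(T) .
$$
By induction on the order of derivatives, it follows that $m_x(\log^+ |F|) = O(T)$ for every $F \in S_0$. Together with (\ref{jensen}), this proves the second assertion on $S_0$, and hence on $S$. \qed

\smallskip

Let $\mathcal{G} = \{ Q, \psi_1, \ldots, \psi_m, H_0, \ldots, H_l \}$ and $\ell = \sum_{F \in \mathcal{G}} |\log |F||$. By the Claim, there is $\vartheta > 0$ such that $\vartheta \, m_x(\ell) \leq T/2$ for large $x$. Let $\mathcal{W}$ be the set of semivaluations $w$ on $S$ that satisfy (2) and $|w(F)| \leq 1$ for $F \in \mathcal{G}$. For each $F \in S$ the numbers $w(F)$, $w \in \mathcal{W}$, are bounded below. So $\mathcal{W}$ is compact for pointwise convergence.

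We show that for all $b_0, \ldots, b_l \geq 0$ there is $w \in \mathcal{W}$ with
\begin{equation}\label{negative}
b_0 \, w(H_0) + \cdots + b_l \, w(H_l) + \nu(w) \leq -\vartheta .
\end{equation}
By (\ref{jensen}), the function $g = \sum b_j \log |H_j| + \log^+ \max_i |\psi_i|$ satisfies $m_x(g) \geq T - O(1)$. Given a finite set $\mathcal{F} \subset S_0 \setminus \{0\}$, put
$$
e_{\mathcal{F}} = 1 + \sum_{F \in \mathcal{F}} \sum_{\partial} \log^+ |\partial F/F| .
$$
For every integer $k \geq 1$, the mean $m_x(g - \vartheta \ell - k e_{\mathcal{F}})$ is positive when $x$ is large. So there is a point $q = q(\mathcal{F}, k) \in \C \times U$, at which no element of $\mathcal{F} \cup \mathcal{G}$ vanishes, such that
\begin{equation}\label{point}
g(q) \geq \vartheta \, \ell(q) + k \, e_{\mathcal{F}}(q) .
\end{equation}
Since $g \leq (1 + \sum b_j) \, \ell$, we have $1/\ell(q) \leq e_{\mathcal{F}}(q)/\ell(q) \leq (1 + \sum b_j)/k$.

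Take an ultrafilter containing the tails of the directed set of pairs $(\mathcal{F}, k)$, and define
$$
w(F) = -\lim \frac{\log |F(q)|}{\ell(q)} , \qquad F \in S .
$$
Then $|w| \leq 1$ on $\mathcal{G}$, and $w(\partial F) \geq w(F)$ on $S_0$. So $w \geq -1$ on the generators of $S$. Since $\ell(q) \to \infty$, the map $w$ vanishes on $\C^*$ and satisfies the ultrametric inequality. It follows that $w$ never takes the value $-\infty$ and that it is a semivaluation in $\mathcal{W}$. Inequality (\ref{negative}) follows from (\ref{point}).

Suppose finally that no $w \in \mathcal{W}$ satisfies (3). Then $w(H_0) \geq 0$ on $\mathcal{W}$. Let $b_0 \to \infty$ in (\ref{negative}) and use compactness. We find that, for all $b_1, \ldots, b_l$, inequality (\ref{negative}) holds for some $w$ with $w(H_0) = 0$. On the compact set $\{ w \in \mathcal{W} : w(H_0) = 0 \}$ we have $w(H_1) \geq 0$, so the argument can be repeated with $b_1 \to \infty$, and so on. Since $\vartheta$ does not depend on the $b_j$, we end with $w \in \mathcal{W}$ such that all the $w(H_j)$ vanish and $\nu(w) \leq -\vartheta$. This $w$ satisfies (3), a contradiction.
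\end{proof}

\begin{proof}[Proof of Theorem~\ref{escape}]
Let $v = \ord_E$, $a$ and $f_1, \ldots, f_l$ be as in Corollary~\ref{vertex}, and write $A = A(E)$.

\smallskip

\noindent \emph{Step 1: renormalization along $E$.} Realize $E$ on a smooth model $\pi : Y \to V$, so that $\pi(E) = \{0\}$. Choose rational functions $s, y_2, \ldots, y_n$ that form local coordinates at a general point $\xi$ of $E$, with $E = \{ s = 0 \}$. Since $\delta(v) = a$, Lemma~\ref{linear} gives
$$
\pi^* Z = s^a \Big( \lambda_1 \, s \frac{\partial}{\partial s} + \sum_{i \geq 2} \lambda_i \frac{\partial}{\partial y_i} \Big) ,
$$
where the $\lambda_i$ are regular at $\xi$ and do not all vanish on $E$.

The Jacobian of $\pi$ in the frame $(s \, \partial/\partial s, \partial/\partial y_i)$ is $s^A$ times a unit at $\xi$. By Cramer's rule, the coefficients of $\pi^*(X - Z)$ in this frame vanish on $E$ to order at least $(k_0 + 1) \, v(\fm) - A$. This order is greater than $a$, because
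$$
A + a = (c + 1) \, a \leq (2n^2 + 1) \, \mu \, v(\fm) = k_0 \, v(\fm) .
$$

Let $U$ be a small polydisc centered at $(1, y(\xi))$, with coordinates $u = (\sigma, y)$, and set $\pi_\eps(\sigma, y) = \pi(\eps \sigma, y)$. The vector fields $X_\eps = \eps^{-a} \pi_\eps^* X$ and $\eps^{-a} \pi_\eps^* Z$ are holomorphic in $(\eps, u)$ near $\{0\} \times \overline{U}$. At $\eps = 0$ both are equal to
$$
X_0 = \sigma^a \Big( \lambda_1|_E \, \sigma \frac{\partial}{\partial \sigma} + \sum_{i \geq 2} \lambda_i|_E \, \frac{\partial}{\partial y_i} \Big) ,
$$
which is a non-zero derivation of the field $L = \C(E)(\sigma)$. For $\eps$ and $\tau$ small and $u \in U$, the map
$$
\Phi(\eps, \tau, u) = \pi_\eps \big( \exp(\tau X_\eps)(u) \big) = \phi_{\pi_\eps(u)}(\tau/\eps^a)
$$
is holomorphic with values in $B$. Hence each arc $\gamma(\eps) = \pi_\eps(u)$ satisfies the lower bound of the theorem. We assume that none of them satisfies the upper bound, that is,
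\begin{equation}\label{assumption}
\lim_{\eps \to 0} |\eps|^a \, d_X(\pi_\eps(u)) = \infty \quad \text{for every } u \in U ,
\end{equation}
and we derive a contradiction.

\smallskip

\noindent \emph{Step 2: entire functions.} Fix $u \in U$ and $r > 0$. By (\ref{assumption}), the map $\Phi(\cdot, \cdot, u)$ extends holomorphically, with values in $B$, to the points with $|\tau| < r$ and $\eps \neq 0$ small. Being bounded, it extends across $\eps = 0$. So the Taylor coefficients of $\Phi$ with respect to $\eps$ are entire in $\tau$ for each $u$. By Hartogs' lemma, they are holomorphic on $\C \times U$.

For $g \in L$, let $\widehat{g}(\tau, u) = g(\exp(\tau X_0)(u))$, a meromorphic function near $\{0\} \times U$. The map $g \mapsto \widehat{g}$ is a field embedding, and it takes $X_0$ to $\partial/\partial \tau$. If $f \neq 0$ is a polynomial, the coefficients of $f \circ \pi_\eps$ as a series in $\eps$ belong to $L$. Denote by $f^\circ$ the leading one, which is the coefficient of $\eps^{v(f)}$. Then $\widehat{f^\circ}$ is the coefficient of $\eps^{v(f)}$ in $f \circ \Phi$, so it is holomorphic on $\C \times U$.

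The function $\sigma$ and the non-zero elements of $\C(E)$ are quotients of such leading coefficients. Hence there are polynomials $q_1, \ldots, q_m$ such that the $q_i^\circ$ generate the field $L$. Set $\psi_i = \widehat{q_i^\circ}$. Since $X_0 \neq 0$, these functions are not all independent of $\tau$. With $S_0$ as above, every $\widehat{g}$ lies in the fraction field of $S_0$.

We also have $\det(\partial \pi_\eps/\partial u) = \eps^A (j_0 + O(\eps))$ with $j_0 \in L \setminus \{0\}$. The coefficient of $\eps^A$ in $\det(\partial \Phi/\partial u)$ is therefore
$$
J = \widehat{j_0} \, \det \frac{\partial \exp(\tau X_0)(u)}{\partial u} .
$$
In particular, $J$ is a non-zero holomorphic function on $\C \times U$.

\smallskip

\noindent \emph{Step 3: an approximate flow.} Consider the series
$$
\Theta(\eps, \tau, u) = \pi_\eps \big( \exp(\tau X_0)(u) \big) = \sum_{k \geq 1} \eps^k \, \Theta_k(\tau, u) .
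$$
The components of the $\Theta_k$ have the form $\widehat{g}$ with $g \in L$. Let $\mathcal{J} = \det(\partial \Theta/\partial u)$. Let $\mathcal{J}_i$ be the determinant obtained by replacing the $i$-th column by $Z \circ \Theta - \eps^a \, \partial \Theta/\partial \tau$. Since $\eps^{-a} \pi_\eps^* Z = X_0 + O(\eps)$, this vector is a combination of the $\partial \Theta/\partial u_i$ with coefficients $O(\eps^{a+1})$. Thus
\begin{equation}\label{orders}
\mathcal{J} = \eps^A \big( J + O(\eps) \big) , \qquad
\mathcal{J}_i = O(\eps^{A + a + 1}) , \qquad
f \circ \Theta = \eps^{v(f)} \big( \widehat{f^\circ} + O(\eps) \big) ,
\end{equation}
where $f$ ranges over $f_1, \ldots, f_l, q_1, \ldots, q_m$.

These relations involve only finitely many $\Theta_k$. They remain valid if $\Theta$ is replaced by a truncation of high order, and we make this replacement. Let $Q \in S_0$ be a common denominator for the remaining $\Theta_k$, and set $S = S_0[1/Q]$. Then $h(f) = f \circ \Theta$ defines a homomorphism $\C[z] \to S[\eps]$. By Cramer's rule, every polynomial $f$ satisfies
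\begin{equation}\label{cramer}
\mathcal{J} \, h(Zf) = \mathcal{J} \, \eps^a \, \frac{\partial h(f)}{\partial \tau} + \sum_i \mathcal{J}_i \, \frac{\partial h(f)}{\partial u_i} .
\end{equation}

\smallskip

\noindent \emph{Step 4: a competitor of $v$.} By (\ref{orders}), the holomorphic functions $H_0 = J$ and $H_j = \widehat{f_j^\circ}$, $1 \leq j \leq l$, belong to $S$. Let $w$ be the semivaluation given by Lemma~\ref{nevanlinna}. For $\eta > 0$, consider the Gauss semivaluation on $S[\eps]$ defined by
$$
w_\eta \Big( \sum \eps^k F_k \Big) = \min_k \big( k + \eta \, w(F_k) \big) .
$$
The derivations $\partial/\partial \tau$ and $\partial/\partial u_i$ are $w_\eta$-bounded. Only finitely many elements of $S[\eps]$ occur in (\ref{orders}). So, for $\eta$ small, we have $w_\eta(h(z_j)) > 0$ and
$$
w_\eta(\mathcal{J}) = A + \eta \, w(H_0) , \qquad
w_\eta(\mathcal{J}_i) \geq w_\eta(\mathcal{J}) + a , \qquad
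w_\eta(h(f)) = v(f) + \eta \, w(\widehat{f^\circ}) ,
$$
with $f$ as in (\ref{orders}). By Lemma~\ref{jacobian}, $v' = w_\eta \circ h$ belongs to $\Val$, and
\begin{equation}\label{competitor}
A(v') \leq A(v) + \eta \, w(H_0) , \qquad
v'(f_j) = v(f_j) + \eta \, w(H_j) , \qquad
v'(q_i) = v(q_i) + \eta \, w(\psi_i) .
\end{equation}
By (\ref{cramer}), we have $v'(Zf) \geq v'(f) + a$ for every polynomial $f$. Hence $\Lambda(v') \geq \delta(v') \geq a$.

The vector $(w(H_0), \ldots, w(H_l))$ is lexicographically non-positive. Therefore (\ref{competitor}) and Corollary~\ref{vertex} force $v' = v$. But then (\ref{competitor}) gives $w(H_0) \geq 0$, $w(H_j) = 0$ for $j \geq 1$, and $w(\psi_i) = 0$ for all $i$. This contradicts Lemma~\ref{nevanlinna}(3). Hence (\ref{assumption}) fails and the theorem is proved.
\end{proof}

\section{The cone of extremal valuations}\label{polyhedron}

It remains to prove Proposition~\ref{structure}. The statement is trivial for $n = 1$, so we assume that $n \geq 2$.

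Let $\fa_k \subset \cR$ be the ideal generated by the products $(Z^{k_1} z_{j_1}) \cdots (Z^{k_s} z_{j_s})$ with all $k_i \geq 1$ and $k_1 + \cdots + k_s \geq k$. These ideals are $\fm$-primary and form a graded sequence, that is, $\fa_k \fa_{k'} \subset \fa_{k + k'}$. As usual we set $v(\fa_\bullet) = \inf_k v(\fa_k)/k = \lim_k v(\fa_k)/k$. Then $v(\fa_\bullet) = \Lambda(v)$. So $c$ is the log canonical threshold of $\fa_\bullet$, and by \cite[Corollary 6.9]{JM},
\begin{equation}\label{limit}
c = \lim_{k \to \infty} k \, \lct(\fa_k) .
\end{equation}
Thus Proposition~\ref{structure} says, for this particular sequence, that the valuations computing the threshold behave as conjectured in \cite{JM} and \cite{XZ}. We deduce it from the piecewise linearity of $\delta$ and from the published results listed below. The terminology is that of \cite{KM} and \cite{Bi}, and $A_{W,\Delta}$ denotes the log discrepancy with respect to a pair $(W, \Delta)$.

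\begin{itemize}
\item[(a)] If $(W, \Delta)$ is log canonical, every valuation with $A_{W,\Delta}(v) = 0$ lies in a cone of any given log resolution. The same holds for pairs defined by a rational power of an ideal. See \cite[Corollary 5.4]{JM} and \cite[Section 2.2]{Xu}.

\item[(b)] Let $W$ be a klt variety and let $\fc_\bullet$ be a graded sequence of ideals on $W$. If $\inf_v A_W(v)/v(\fc_\bullet)$ is finite, then it is attained by a quasi-monomial valuation \cite[Theorem 1.1]{Xu}.

\item[(c)] Let $(V, \Gamma)$ be klt, and consider finitely many exceptional divisors with log discrepancy less than $1$. They are exactly the exceptional divisors of a projective birational morphism $Y' \to V$ with $Y'$ $\Q$-factorial. The variety $Y'$ is of Fano type over $V$. The minimal model program over $V$ can be run for any $\Q$-divisor on $Y'$, and it ends with a model on which the divisor is semiample \cite[Corollaries 1.4.3 and 1.3.2]{BCHM}.

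\item[(d)] There is an integer $N_0$, depending only on $n$, with the following property. Let $Y''$ be a birational model of Fano type over $V$. Let $(Y'', B'')$ be log canonical, with coefficients of the form $1 - 1/k$ and with $-(K_{Y''} + B'')$ nef over $V$. Then there is $B^+ \geq B''$ such that, over a neighborhood of the origin, $(Y'', B^+)$ is log canonical and $N_0 (K_{Y''} + B^+) \sim 0$ \cite[Theorem 1.8]{Bi}.
\end{itemize}

\begin{lemma}\label{cones}
In each cone of a log smooth model, the extremal valuations and the trivial valuation form a finite union of rational simplicial cones. There is an extremal divisorial valuation, and $c$ is rational.
\end{lemma}

\begin{proof}
By Lemma~\ref{linear}, the cone can be subdivided into rational simplicial cones on which $\delta$ is linear. On each of them $A - c\delta$ is a non-negative linear form, so its zero set is a face. The first assertion now follows from Lemma~\ref{invariant}. By (b), some cone contains an extremal valuation, and hence one of the form $\ord_E$. Then $c = A(E)/\delta(\ord_E)$ is rational.
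\end{proof}

The next lemma follows the use of complements in \cite{Xu} and \cite{BLX}.

\begin{lemma}\label{model}
Let $E_1, \ldots, E_r$ be prime divisors whose valuations are extremal, and set
$$
\fb_k = \{ f \in \cR : \ord_{E_i}(f) \geq k A(E_i) \text{ for every } i \} .
$$
\begin{enumerate}
\item We have $v(\fb_{N_0}) \leq N_0 \, A(v)$ for every $v \in \Val$.
\item There is a projective birational morphism $W \to V$, with $W$ $\Q$-factorial and klt, whose reduced exceptional divisor $E_W$ consists of some of the $E_i$. The pair $(W, E_W)$ is log canonical, and $G = K_{W/V} + E_W$ satisfies $\cO_W(-kG) = \fb_k \cO_W$ for some $k \geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\ord_{E_i}(\fa_k) \geq k A(E_i)/c$. Take $k$ large and a rational number $t$ slightly smaller than $\lct(\fa_k)$. By (\ref{limit}), the pair $(V, \fa_k^t)$ is klt and the log discrepancies of the $E_i$ are less than $1/(N_0 + 1)$. Replacing $\fa_k^t$ by $t$ times the average of many general divisors of $\fa_k$, we get a klt pair $(V, \Gamma)$ with the same property.

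Let $Y' \to V$ be the extraction of the $E_i$ given by (c). The crepant pull-back of $\Gamma$ is greater than or equal to
$$
B' = \Big( 1 - \frac{1}{N_0 + 1} \Big) \sum_i E_i .
$$
Run the minimal model program over $V$ for $-(K_{Y'} + B')$, and let $(Y'', B'')$ be the result. The crepant pull-back of $\Gamma$ to $Y''$ is greater than or equal to $B''$. So $(Y'', B'')$ is klt and $Y''$ is of Fano type over $V$.

Let $\Delta$ be the image in $V$ of the divisor $B^+$ given by (d). Near the origin, $(V, \Delta)$ is log canonical and $N_0 \Delta$ is the divisor of some $f \in \cR$. By the negativity lemma,
$$
0 \leq A_{V,\Delta}(E_i) \leq A_{Y'',B''}(E_i) \leq A_{Y',B'}(E_i) = \frac{1}{N_0 + 1} .
$$
Since $N_0 \, A_{V,\Delta}(E_i)$ is an integer, it is zero. Thus $f \in \fb_{N_0}$. This proves (1) for valuations centered at the origin. For the others, $v(\fb_{N_0}) = 0$.

For (2), run the minimal model program on $Y'$ for
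$$
-\sum A(E_i) E_i = -\Big( K_{Y'/V} + \sum E_i \Big) ,
$$
and let $W$ be the result. It is $\Q$-factorial and klt. The crepant pull-back of $\Delta$ to $W$ is greater than or equal to $E_W$, so $(W, E_W)$ is log canonical. The program preserves sections, so $H^0(W, \cO_W(-kG)) = \fb_k$ for divisible $k$. Finally, $-G$ is semiample.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{structure}]
We first describe the set $\Sigma_{\rm qm}$ of quasi-monomial extremal valuations, which is not empty by Lemma~\ref{cones}. Let
$$
I = \bigcap_E \, \{ f \in \cR : \ord_E(f) \geq N_0 \, A(E) \} ,
$$
where $\ord_E$ ranges over all the extremal divisorial valuations. By (\ref{compare}) we have $A(E) \leq c \mu \ord_E(\fm)$, so all the ideals in this intersection contain one fixed power of $\fm$. Hence $I$ is the intersection of finitely many of them.

Lemma~\ref{model}(1) then gives $v(I) \leq N_0 \, A(v)$ on $\Val$. By the definition of $I$, equality holds at every extremal divisorial valuation. By Lemma~\ref{cones} and continuity, it holds on all of $\Sigma_{\rm qm}$. It follows from (a) that $\Sigma_{\rm qm}$ lies in the cones of a log resolution of $I$. By Lemma~\ref{cones} again, $\Sigma_{\rm qm}$ and the trivial valuation form a finite union of rational simplicial cones. It remains to show that there are no other extremal valuations.

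Apply Lemma~\ref{model}(2) to the divisors $E_i$ that span the edges of these cones. For $v \in \Val$ with $A(v) < \infty$ we have
$$
A(v) - v(G) = A_W(v) - v(E_W) = A_{W,E_W}(v) \geq 0 .
$$
On each of our cones the function $v(G) = v(\fb_k)/k$ is concave and homogeneous, and it is at least $A$ on the edges. Since $A$ is linear, we obtain
\begin{equation}\label{equality}
A(v) = v(G) \quad \text{for } v \in \Sigma_{\rm qm} .
\end{equation}

Set $\rho(v) = c\Lambda(v) - v(G)$. The coefficients of $G$ are the numbers $A(E_i)$, and $\ord_{E_i}(\fa_k) \geq k A(E_i)/c$. So, for divisible $k$, there is an ideal $\fd_k \subset \cO_W$ with $\fa_k \cO_W = \fd_k \cdot \cO_W(-(k/c) G)$. Thus
\begin{equation}\label{rho}
\rho(v) = c \lim_k \frac{v(\fd_k)}{k} \geq 0 \quad \text{and} \quad
A(v) - c\Lambda(v) = A_W(v) - v(E_W) - \rho(v) .
\end{equation}

Now let $w$ be any extremal valuation, and let $\fc_k = \{ f \in \cO_W : w(f) \geq k \}$ be its valuation ideals on $W$. Since $w(\fc_\bullet) \geq 1$, statement (b) provides a quasi-monomial valuation $v$ with $v(\fc_\bullet) = 1$ and $A_W(v) \leq A_W(w)$. Every ideal $\fa \subset \cO_W$ satisfies $\fa^k \subset \fc_{\lfloor k w(\fa) \rfloor}$ for all $k$, and hence $v(\fa) \geq w(\fa)$. In particular $v(E_W) \geq w(E_W)$ and $\rho(v) \geq \rho(w)$. By (\ref{rho}),
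$$
A(v) - c\Lambda(v) \leq A(w) - c\Lambda(w) = 0 .
$$
So $v$ belongs to $\Sigma_{\rm qm}$, and (\ref{equality}) gives $\rho(v) = 0$. Therefore $\rho(w) = 0$, which means that
$$
A_{W,E_W}(w) = A(w) - w(G) = 0 .
$$
By (a), the valuation $w$ is quasi-monomial. This proves Proposition~\ref{structure} and completes the proofs of Theorem~\ref{escape}, Theorem~\ref{painleve} and the Main Theorem.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Bi]{Bi} C. Birkar, Anti-pluricanonical systems on Fano varieties, \emph{Ann. of Math.} 190 (2019), 345--463.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010), 405--468.

\bibitem[BLX]{BLX} H. Blum, Y. Liu and C. Xu, Openness of K-semistability for Fano varieties, \emph{Duke Math. J.} 171 (2022), 2753--2797.

\bibitem[CS]{CS} C. Camacho and P. Sad, Invariant varieties through singularities of holomorphic vector fields, \emph{Ann. of Math.} 115 (1982), 579--595.

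\bibitem[FRR]{FRR} A. C. Ferreira, J. C. Rebelo and H. Reis, Complete commuting vector fields and their singular points in dimension~$2$, arXiv:1809.09255.

\bibitem[Fu]{Fu} A. Fujiki, On automorphism groups of compact K\"ahler manifolds, \emph{Invent. Math.} 44 (1978), 225--258.

\bibitem[Ga]{Ga} P. Gauduchon, Le th\'eor\`eme de l'excentricit\'e nulle, \emph{C. R. Acad. Sci. Paris} 285 (1977), 387--390.

\bibitem[GR]{GR} \'E. Ghys and J. C. Rebelo, Singularit\'es des flots holomorphes II, \emph{Ann. Inst. Fourier} 47 (1997), 1117--1174.

\bibitem[GL]{GL} X. G\'omez-Mont and I. Luengo, Germs of holomorphic vector fields in $\C^3$ without a separatrix, \emph{Invent. Math.} 109 (1992), 211--219.

\bibitem[G1]{G1} A. Guillot, Sur les \'equations d'Halphen et les actions de ${\rm SL}_2(\C)$, \emph{Publ. Math. IH\'ES} 105 (2007), 221--294.

\bibitem[G2]{G2} A. Guillot, Vector fields, separatrices and Kato surfaces, \emph{Ann. Inst. Fourier} 64 (2014), 1331--1361.

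\bibitem[Ha]{Ha} W. K. Hayman, \emph{Meromorphic functions}, Clarendon Press, Oxford, 1964.

\bibitem[ISY]{ISY} T. Ito, B. Sc\'ardua and Y. Yamagishi, On holomorphic flows on Stein surfaces: transversality, dicriticalness and stability, arXiv:1407.4553.

\bibitem[Iv]{Iv} S. Ivashkovich, Extension properties of meromorphic mappings with values in non-K\"ahler complex manifolds, \emph{Ann. of Math.} 160 (2004), 795--837.

\bibitem[JM]{JM} M. Jonsson and M. Musta\c{t}\u{a}, Valuations and asymptotic invariants for sequences of ideals, \emph{Ann. Inst. Fourier} 62 (2012), 2145--2209.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Li]{Li} D. Lieberman, Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds, in \emph{Fonctions de plusieurs variables complexes III}, Lecture Notes in Math. 670, Springer, 1978, 140--186.

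\bibitem[Mc]{Mc} M. McQuillan, Diophantine approximations and foliations, \emph{Publ. Math. IH\'ES} 87 (1998), 121--174.

\bibitem[PS]{PS} J. V. Pereira and R. Svaldi, Effective algebraic integration in bounded genus, arXiv:1612.06932.

\bibitem[Re]{Re} J. C. Rebelo, Singularit\'es des flots holomorphes, \emph{Ann. Inst. Fourier} 46 (1996), 411--428.

\bibitem[RR1]{RR1} J. C. Rebelo and H. Reis, $2$-dimensional Lie algebras and separatrices for vector fields on $(\C^3,0)$, arXiv:1410.3527.

\bibitem[RR2]{RR2} J. C. Rebelo and H. Reis, Global dynamics and perspectives on singularities of holomorphic foliations, arXiv:2301.05534.

\bibitem[Ro]{Ro} W. Rothstein, Ein neuer Beweis des Hartogsschen Hauptsatzes und seine Ausdehnung auf meromorphe Funktionen, \emph{Math. Z.} 53 (1950), 84--95.

\bibitem[Siu]{Siu} Y.-T. Siu, Analyticity of sets associated to Lelong numbers and the extension of closed positive currents, \emph{Invent. Math.} 27 (1974), 53--156.

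\bibitem[Xu]{Xu} C. Xu, A minimizing valuation is quasi-monomial, \emph{Ann. of Math.} 191 (2020), 1003--1030.

\bibitem[XZ]{XZ} C. Xu and Z. Zhuang, Open problems in K-stability of Fano varieties, arXiv:2601.15576.

\end{thebibliography}

\end{document}
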